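\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\C}{\mathcal C}
\newcommand{\Cp}{\mathcal C_{+1}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ow}{\mathfrak o}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\M}{\mathrm M}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
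\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Functor morphing, types and dimensions]{Functor morphing, types, and dimensions of representations of automorphism groups of modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the dimension of an irreducible representation of the automorphism group of a finite module from its functor morphing. We prove that every such representation is obtained from a representation of a product of finite general linear groups by one Heisenberg twist and one induction. As a consequence the dimensions are given by polynomials, in every residue characteristic. The rest of Onn's conjectures turns out to be false: the group algebras of $\GL_n(\Z/p^{10})$ and $\GL_n(\F_p[t]/t^{10})$ need not be isomorphic.
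\end{abstract}
\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

The irreducible representations of $\GL_n(\F_q)$ have been known since the work of Green \cite{Green}, and their dimensions are given by a hook formula in which $q$ is a formal variable. No such list is available when $\F_q$ is replaced by a finite quotient $\Ow_\ell=\Ow/\pi^\ell$ of the ring of integers $\Ow$ of a non-archimedean local field. Inductive arguments soon lead from $\GL_n(\Ow_\ell)$ to automorphism groups of more complicated modules.

\smallskip

Crisp, Meir and Onn \cite{CMO} therefore consider all the groups $\Aut_R(M)$ together, where $M$ is a finite module over a finite ring $R$. They link the representations of these groups by a correspondence called \emph{functor morphing}, which lowers a numerical degree until it reaches a representation that is morphed to itself. This raises three questions.
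\begin{enumerate}
\item[(a)] How is the dimension of a representation determined by its functor morphing?
\item[(b)] What lies at the bottom of the hierarchy?
\item[(c)] To what extent do the dimensions for $\GL_n(\Ow_\ell)$ depend only on the residue field?
\end{enumerate}

Throughout, $\Ow$ has uniformiser $\pi$ and residue field $\F_q$ of characteristic $p$. Representations are finite dimensional over an algebraically closed field $K$ of characteristic zero. An \emph{algebra} is a unital $\Ow$-algebra of finite cardinality, and subalgebras contain $1$. We write $J(A)$ for the Jacobson radical of an algebra $A$, we put $\ol A=A/J(A)$, and $\len$ denotes length over $\Ow$.

\subsection{Main results}
Let $M_1,\ldots,M_r$ be non-isomorphic finite indecomposable modules over an algebra $R$, and let $q_i=|\ol{\End_R(M_i)}|$. Let $\C$ be the category of modules $M=\bigoplus_iM_i^{a_i}$ with $a_i\in\N_0$, and let $\Cp$ be the category of linear functors from $\C$ to finite $\Ow$-modules. Write $G\prec F$ if $G$ is isomorphic to a proper subquotient of $F$. Let $\ol{KF(M)}$ be the largest subrepresentation of the permutation representation $KF(M)$ of $\Aut_R(M)$ that is disjoint from $KG(M)$ for all $G\prec F$. By \cite[Theorems A and B]{CMO}, each $V\in\Irr(\Aut_R(M))$ occurs in $\ol{KF(M)}$ for a unique $F$, and
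\begin{equation}\label{eq:theta}
\ol{KF(M)}\cong\bigoplus_V V\otimes\wt V^*,
\end{equation}
where the $\wt V$ are pairwise non-isomorphic irreducible representations of $\Aut(F)$. The pair $(F,\wt V)$ is the functor morphing of $V$. All of $\Irr(\Aut(F))$ occurs when $M$ is large enough \cite{CMO}, and Meir \cite{Meir} has decided which representations occur for a given $M$. We determine all the multiplicities.

\begin{thmABC}\label{thm:A}
For $F\in\Cp$ and $U\in\Irr(\Aut(F))$ there are finite sets $\Lambda_1,\ldots,\Lambda_r\subset\N_0$ such that the following holds for every $M=\bigoplus_iM_i^{a_i}$. The pair $(F,U)$ is the functor morphing of some $V\in\Irr(\Aut_R(M))$ if and only if $a_i>c$ for all $i$ and all $c\in\Lambda_i$. In that case
\[
\dim V=\dim U\cdot\frac{|F(M)|}{|\Aut(F)|}\prod_{i=1}^r\prod_{c\in\Lambda_i}\bigl(1-q_i^{\,c-a_i}\bigr).
\]
\end{thmABC}

The sets $\Lambda_i$ are computed by an explicit recursion in Section \ref{sec:frames}.

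\smallskip

If $V$ is morphed to itself, then \cite[Theorem D]{CMO} leaves three possibilities: the group is a direct product, or $V$ is induced from a smaller automorphism group, or a certain graph is a union of loops. No reduction is given in the third case, which includes $\GL_n(\Ow_\ell)$ for $\ell\geq2$. Our next result removes this case, and needs no hypothesis on $V$. We state it for unit groups of algebras. This is the same family of groups, since $\Aut_R(M)=\End_R(M)^\times$ and $A^\times$ is the automorphism group of the right $A$-module $A$.

\begin{thmABC}\label{thm:B}
Let $A$ be an algebra. There is a canonical $A^\times$-set $\mathcal T(A)$ of triples $(B,I,\zeta)$, called \emph{types}, where $B$ is a subalgebra of $A$, $I$ is an ideal of $B$ with $J(B)^2\subseteq I\subseteq J(B)$, and $\zeta$ is a $B^\times$-invariant linear character of $1+I$, such that:
\begin{enumerate}
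\item For each type, $1+J(B)$ has a unique irreducible representation above $\zeta$. It has dimension $|J(B)/I|^{1/2}$ and extends to a representation $\kappa$ of $B^\times$.
\item For any choice of these extensions, the functors $\sigma\mapsto\Ind_{B^\times}^{A^\times}(\kappa\otimes\sigma)$ give an equivalence
\[
\bigoplus_{(B,I,\zeta)\in\mathcal T(A)/A^\times}\Rep\bigl(\ol B^\times\bigr)\xrightarrow{\ \sim\ }\Rep(A^\times).
\]
\end{enumerate}
\end{thmABC}

Each $\ol B^\times$ is a product of general linear groups over finite fields, so the hierarchy ends with Green's representations. The types are constructed from linear characters alone. The Heisenberg factor $\kappa$ cannot be avoided; see \S\ref{ex:heis}.

\smallskip

Onn \cite{Onn} conjectured that the group algebra of $G_\lambda(\Ow)=\Aut_\Ow(\bigoplus_i\Ow_{\lambda_i})$ depends only on the partition $\lambda$ and on $q$. He conjectured further that the dimensions of the irreducible representations, and the number of representations of each dimension, are polynomials in $q$. We prove the assertion about dimensions. For an algebra with $\ol A=\prod_i\M_{n_i}(\F_{q^{d_i}})$, put $\Pi_A(x)=\prod_i\prod_{j=1}^{n_i}(x^{d_ij}-1)$, so that $|A^\times|=q^u\Pi_A(q)$ for some $u\in\N_0$.

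\begin{thmABC}\label{thm:C}
Every irreducible representation of $A^\times$ has dimension $f(q)$ for a monic divisor $f\in\Z[x]$ of $x^u\Pi_A(x)$. In particular, the dimensions for $G_\lambda(\Ow)$ are values of finitely many polynomials that depend only on $\lambda$, with no restriction on $\Ow$ or $p$.
\end{thmABC}

The other assertions of Onn's conjectures fail. Let $W(\F_q)$ denote the ring of Witt vectors.

\begin{thmABC}\label{thm:D}
For every prime $p>10^5$ there is an integer $n$ such that, for every power $q$ of $p$, the group $\GL_n(\F_q[t]/t^{10})$ has an irreducible representation whose dimension is not that of any irreducible representation of $\GL_n(W(\F_q)/p^{10})$. In particular,
\[
K\GL_n(\F_p[t]/t^{10})\not\cong K\GL_n(\Z/p^{10}).
\]
\end{thmABC}

The integer $n$ produced by the proof is very large. We do not treat small primes or lengths $3\leq\ell\leq9$, and we do not claim a closed-form list of the types.

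\subsection{Context and related works}

\subsubsection{Functor morphing and tensor categories}
Meir's criterion \cite{Meir} is phrased through fixed vectors of certain subgroups of $\Aut(F)$. The first assertion of Theorem \ref{thm:A} is a numerical description of the same set, and the dimension formula is the new part. Knop \cite{Knop} computes the categorical dimensions of simple objects in semisimple tensor envelopes, which interpolate $\dim V$ for large $M$. Theorem \ref{thm:A} is a product formula that holds for every $M$. For $\GL_n(\F_q)$, where functor morphing is the correspondence studied by Gurevich and Howe \cite{GH}, it is a rewriting of Green's formula, and this is the base of our induction.

\subsubsection{Unit groups of algebras}
For a nilpotent $\F_q$-algebra $J$, Gutkin's conjecture, proved by Halasi \cite{Halasi}, says that every irreducible representation of $1+J$ is induced from a linear character of $1+J'$ for a subalgebra $J'$. This was extended to unit groups of split basic algebras by Szegedy \cite{Szegedy}; see also \cite{AD}. Theorem \ref{thm:B} is a counterpart for arbitrary $\ol A$.

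Several ideas in its proof have a history. The commutator pairing is central in the arguments of Halasi and Boyarchenko \cite{Boy}. The expressions $(1+bz)(1+zb)^{-1}$ are familiar from Vaserstein's description of $K_1$. Our descent is modelled on the reduction process of Boyarchenko and Drinfeld for nilpotent groups \cite{BD}, and its outcome resembles Duflo's theory for algebraic groups \cite{Duflo}. Extending a Heisenberg representation by way of a Sylow subgroup is a device used for regular representations in \cite{SS}. For $\GL_n(\Ow_\ell)$, the Jordan decompositions of Hill \cite{Hill} and Chen \cite{Chen} reduce to nilpotent orbits, and Theorem \ref{thm:B} applies to those as well.

\subsubsection{Onn's conjectures}
The conjectures hold for modules of rank two \cite{Onn}. The group algebra of $\GL_n(\Ow_\ell)$ depends only on $q$ when $\ell=2$ \cite{Singla}. By a theorem of Hadas \cite{Hadas}, the two group algebras in Theorem \ref{thm:D} are isomorphic when $p$ is large relative to $n$. Jackson \cite{Jackson} proved that the dimensions for $\GL_n(\Ow_\ell)$ are values of finitely many polynomials when $p$ is large and fixed, and Theorem \ref{thm:C} removes both conditions. Our counterexample encodes an equation by an incidence configuration, in the tradition of von Staudt and Mn\"ev. Non-polynomial class numbers for pattern groups were found in \cite{HP}. The difficulty for $\GL_n$ is to isolate one configuration by means of one dimension, and this is where we need Theorem \ref{thm:B}.

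\section{Frames and a proof of Theorem \ref{thm:A}}\label{sec:frames}

\subsection{Green's formula}
The irreducible representations of $\GL_m(\F_Q)$ correspond to the functions $\rho\mapsto\lambda(\rho)$, from cuspidal representations $\rho$ of the groups $\GL_{d(\rho)}(\F_Q)$ to partitions, with $\sum_\rho d(\rho)|\lambda(\rho)|=m$. The dimension is
\begin{equation}\label{eq:green}
\prod_{j=1}^m(Q^j-1)\cdot\prod_\rho\frac{Q^{d(\rho)n(\lambda(\rho))}}{\prod_h(Q^{d(\rho)h}-1)},
\end{equation}
where $h$ runs over the hook lengths of $\lambda(\rho)$ and $n(\lambda)=\sum_j(j-1)\lambda_j$. This expression is a polynomial in $Q$; see \cite{Green} and \cite[Chapter IV]{Mac}. We normalise so that the trivial representation has $\lambda(\mathbf 1)=(m)$.

\subsection{Frames}
Let $S_i$ be the simple top of the projective functor $P_i=\Hom_R(M_i,-)$. Its endomorphism ring is a field $E_i$ with $q_i$ elements. For $a\in\N_0^r$ put $P_a=\bigoplus_iP_i^{a_i}$. By Yoneda's Lemma $F(M)=\Hom(P_a,F)$, and we regard $KF(M)$ as the space of functions on this set.

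\begin{definition}
A \emph{frame} is a triple $\cF=(F,F_0,\Sigma)$, where $F_0,\Sigma\subseteq F$ in $\Cp$ and both $F/F_0$ and $\Sigma$ are semisimple. Its group is
\[
N(\cF)=\{g\in\Aut(F)\mid (g-1)F_0=0,\ (g-1)F\subseteq\Sigma\}.
\]
This group acts on the space $\cH_a(\cF)$ of functions $f:\Hom(P_a,F)\to K$ such that
\begin{enumerate}
\item[(H1)] $f(\phi)=0$ unless $\im\phi+F_0=F$;
\item[(H2)] $\sum_{h\in\Hom(P_a,L)}f(\phi+h)=0$ for every $\phi$ and every simple $L\subseteq\Sigma$.
\end{enumerate}
\end{definition}

Both conditions can be checked separately on each fibre of $\Hom(P_a,F)\to\Hom(P_a,F/\Sigma)$. Hence $\cH_a(\cF)$ is a direct sum of subspaces supported on single fibres.

For a representation $\cH$ of a finite group $\Gamma$ and $\tau\in\Irr(\Gamma)$, put
\[
\delta(\cH,\tau)=|\Gamma|\dim\Hom_\Gamma(\tau,\cH)/\dim\tau.
\]
This is the scalar by which the central element $\sum_{g}\tr(g^{-1}\mid\cH)\,g$ acts on $\tau$.

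\begin{lemma}\label{lem:standard}
Let $\cF=(F,\rad F,\soc F)$. Then $\ol{KF(M)}=\cH_a(\cF)$. If $U\in\Irr(\Aut(F))$ and $\tau$ is an irreducible constituent of $U|_{N(\cF)}$, then $\delta(\ol{KF(M)},U)=\delta(\cH_a(\cF),\tau)$.
\end{lemma}
\begin{proof}
The space $\ol{KF(M)}$ is the common kernel of all intertwiners $KF(M)\to KG(M)$ with $G\prec F$. Restriction to proper subfunctors gives (H1), and push-forward to $F/L$ gives (H2).

Conversely, by \cite[Proposition 2.23]{CMO} the intertwiners are spanned by the maps $(T_Hf)(d)=\sum_{(c,d)\in H(M)}f(c)$, for $H\subseteq F\oplus G$. Let $f\in\cH_a(\cF)$. If $H\to F$ is not surjective, then $T_Hf=0$ by (H1). If $H\cap F\neq0$, then $T_Hf=0$ by (H2). In the remaining case $F$ is a subquotient of $G$, which is impossible for $G\prec F$.

For the second assertion, only fibres over epimorphisms $P_a\to F/\soc F$ contribute to $\cH_a(\cF)$. If $g\in\Aut(F)$ preserves such a fibre, then $g-1$ has image in $\soc F$ and so kills $\rad F$. The character of $\ol{KF(M)}$ therefore vanishes outside $N(\cF)$. The two central elements in question are thus equal.
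\end{proof}

\subsection{The recursion}

\begin{proposition}\label{prop:recursion}
For every frame $\cF$ and $\tau\in\Irr(N(\cF))$ there are finite sets $\Lambda_i\subset\N_0$ such that
\[
\delta(\cH_a(\cF),\tau)=|\Hom(P_a,F)|\prod_i\prod_{c\in\Lambda_i}(1-q_i^{\,c-a_i})
\]
if $a_i>c$ for all $i$ and all $c\in\Lambda_i$, and $\delta(\cH_a(\cF),\tau)=0$ otherwise.
\end{proposition}
\begin{proof}
We use induction on the length of $F$. Semisimple objects are the same as $r$-tuples of $E_i$-vector spaces. They therefore have duals, and for semisimple $Y,Y'$ the trace identifies $\Hom(Y',Y)$ with the character group of $\Hom(Y,Y')$.

\smallskip
\emph{Case 1: $\Sigma\neq F$.} Write $T=F/(F_0+\Sigma)\cong\bigoplus_iS_i^{t_i}$. Choose $F_1\supseteq F_0$ such that $F_1/F_0$ is a complement to the image of $\Sigma$ in $F/F_0$. Then $F_1+\Sigma=F$ and $F_1\cap\Sigma=F_0\cap\Sigma$. Hence $N(\cF)=D\rtimes N'$, where $D=1+\Hom(T,\Sigma)$ is abelian and $N'$ consists of the elements that are the identity on $F_1$. Restriction to $\Sigma$ identifies $N'$ with $N(\Sigma,F_0\cap\Sigma,\Sigma)$.

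Let $\chi_\gamma$ be the character of $D$ attached to $\gamma:\Sigma\to T$. Its stabiliser in $N'$ is
\[
\{g\mid\gamma g=\gamma\}=N(\cF_\gamma),\qquad\text{where }\cF_\gamma=(\Sigma,F_0\cap\Sigma,\Ker\gamma).
\]
So $\tau$ is induced from $\chi_\gamma\otimes\tau'$ for some $\gamma$ and some $\tau'\in\Irr(N(\cF_\gamma))$.

Each fibre is stable under $N(\cF)$. By (H1), the fibre over $\phi':P_a\to F/\Sigma$ contributes only if the induced map $P_a\to T$ is surjective. There is no such fibre unless $a_i\geq t_i$ for all $i$, and then their number is
\[
|\Hom(P_a,F/\Sigma)|\prod_i\prod_{c=0}^{t_i-1}(1-q_i^{\,c-a_i}).
\]
Fix one of them and lift $\phi'$ to $\phi:P_a\to F_1$. Write the top of $P_a$ as $Y\oplus T$, so that the induced map to $T$ is the projection. Then $Y$ is the top of $P_{a-t}$, and the fibre consists of the maps $\phi+h_1+h_2$ with $h_1\in\Hom(Y,\Sigma)$ and $h_2\in\Hom(T,\Sigma)$.

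The group $D$ translates $h_2$, and $N'$ acts linearly on $(h_1,h_2)$. The $\chi_\gamma$-eigenfunctions are therefore the functions $f_1(h_1)\chi_\gamma(-h_2)$. For such a function, (H1) says that $f_1$ is supported on the maps that surject onto $\Sigma/(F_0\cap\Sigma)$. Condition (H2) for $L$ is automatic if $\gamma(L)\neq0$, and otherwise it is (H2) for $f_1$. So the eigenspace is $\cH_{a-t}(\cF_\gamma)$ as a representation of $N(\cF_\gamma)$. Finally,
\[
\frac{|N(\cF)|}{\dim\tau}=\frac{|D|\,|N(\cF_\gamma)|}{\dim\tau'},\qquad
|\Hom(P_a,F)|=|\Hom(P_a,F/\Sigma)|\,|D|\,|\Hom(P_{a-t},\Sigma)|.
\]
The assertion follows by induction, with
\[
\Lambda_i(\cF,\tau)=\{0,\ldots,t_i-1\}\cup\bigl(t_i+\Lambda_i(\cF_\gamma,\tau')\bigr).
\]

\smallskip
\emph{Case 2: $\Sigma=F$ and $F_0\neq0$.} Let $Y$ be the top of $P_a$. The Fourier transform takes functions on $\Hom(Y,F)$ to functions on $\Hom(F,Y)=\Hom(Y^*,F^*)$. Condition (H2) for $f$ says that $\hat f$ is supported on maps that are injective on $\Sigma$. This is (H1) for the frame $\cF^*=(F^*,\Sigma^\perp,F_0^\perp)$. By Fourier inversion, (H1) for $f$ is likewise (H2) for $\hat f$. Thus $\cH_a(\cF)\cong\cH_a(\cF^*)$, compatibly with the isomorphism $g\mapsto(g^*)^{-1}$ of the two groups. The frame $\cF^*$ has the same length and falls under Case 1.

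\smallskip
\emph{Case 3: $\Sigma=F$ and $F_0=0$.} The group and the representation are products over $i$. We may thus assume that $r=1$ and $N(\cF)=\GL_m(\F_Q)$. By Lemma \ref{lem:standard}, $\cH_a(\cF)$ is the space \eqref{eq:theta} for $\GL_a(\F_Q)$. It is defined over $\mathbb Q$, hence self-dual.

Let $\mu$ be the partition that $\tau$ attaches to the trivial cuspidal representation. By \cite[\S6.1]{CMO}, functor morphing deletes the first row of $\lambda(\mathbf 1)$ and leaves the other partitions unchanged. So $\tau$ occurs if and only if $a-m\geq\mu_1$. Its multiplicity is then $\dim V$, where $V$ is obtained by replacing $\mu$ with $(a-m,\mu)$.

Put $c_j=\mu_j+m-j$ for $1\leq j\leq m$. The condition $a-m\geq\mu_1$ says that $a>c_j$ for all $j$. The new row raises $n(\mu)$ by $|\mu|$. By \cite[I.(1.7)]{Mac}, its hook lengths together with the numbers $a-c_j$ are exactly $1,\ldots,a$. Now \eqref{eq:green} gives
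\[
\frac{\dim V}{\dim\tau}=Q^{|\mu|}\prod_{j=1}^m\frac{Q^{a-c_j}-1}{Q^j-1}=\frac{Q^{am}}{|\GL_m(\F_Q)|}\prod_{j=1}^m(1-Q^{c_j-a}).
\]
So we may take $\Lambda=\{c_1,\ldots,c_m\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By \eqref{eq:theta} and self-duality, the multiplicity of $U$ in $\ol{KF(M)}$ is $\dim V$ if $(F,U)$ is the functor morphing of $V$, and is zero if there is no such $V$. Apply Lemma \ref{lem:standard} and Proposition \ref{prop:recursion}.
\end{proof}

\section{Types and a proof of Theorem \ref{thm:B}}\label{sec:types}

\subsection{Stabilisers of linear characters}

\begin{lemma}\label{lem:stab}
Let $B$ be an algebra, $I\subseteq J(B)$ an ideal, and $\zeta$ a linear character of $1+I$. Then
\[
B_\zeta=\{b\in B\mid\zeta(1+bz)=\zeta(1+zb)\text{ for all }z\in I\}
\]
is a subalgebra that contains $I$, and $B_\zeta^\times$ is the stabiliser of $\zeta$ in $B^\times$.
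\end{lemma}
\begin{proof}
The set $B_\zeta$ contains the centre of $B$. Let $a,b\in B_\zeta$ and $z\in I$. Then $\zeta(1+abz)=\zeta(1+bza)=\zeta(1+zab)$, so $ab\in B_\zeta$. For $z'=z(1+az)^{-1}=(1+za)^{-1}z\in I$ we have
\[
1+(a+b)z=(1+bz')(1+az),\qquad 1+z(a+b)=(1+za)(1+z'b),
\]
so $a+b\in B_\zeta$. For a unit $u$ we have $1+uz=u(1+zu)u^{-1}$, so $u\in B_\zeta$ if and only if $u$ fixes $\zeta$. By finiteness $B_\zeta\cap B^\times=B_\zeta^\times$. Since $1+I$ fixes $\zeta$, we get $I\subseteq B_\zeta$.
\end{proof}

\begin{definition}
A \emph{datum} in $A$ is a triple $(B,I,\zeta)$ as in Lemma \ref{lem:stab}, where $B$ is a subalgebra of $A$ and $B_\zeta=B$. We write $\Rep(B^\times\mid\zeta)$ for the category of representations of $B^\times$ on which $1+I$ acts by $\zeta$.
\end{definition}

Given a datum, put $J=J(B)$ and consider the ideal $C=\{x\in J\mid xJ+Jx\subseteq I\}$. Define
\[
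\omega(x,y)=\zeta(1+xy)\,\zeta(1+yx)^{-1}\qquad(x\in C,\ y\in J).
\]

\begin{lemma}\label{lem:omega}
Let $x\in C$, $y\in J$ and $b\in B$.
\begin{enumerate}
\item $\omega(bx,y)=\omega(x,yb)$ and $\omega(xb,y)=\omega(x,by)$.
\item The group commutator of $1+x$ and $1+y$ lies in $1+I$, and $\zeta$ takes the value $\omega(x,y)$ on it.
\item $\omega$ induces a bicharacter of the additive groups $C/I$ and $J/(I+J^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $xy,yx\in I$, we have $\zeta(1+bxy)=\zeta(1+xyb)$ and $\zeta(1+yxb)=\zeta(1+byx)$. This gives (1). For (2) we use the identity
\[
(1+y)(1-x)^{-1}(1+xy)=(1+yx)(1-x)^{-1}(1+y),
\]
both sides of which equal $(1+y)+(1+y)x(1-x)^{-1}(1+y)$. The group $1+I$ is central in $B^\times/\Ker\zeta$, and $(1-x)^{-1}\in(1+x)(1+I)$, so (2) follows.

By (2), $\omega$ is a bicharacter of the groups $1+C$ and $1+J$. It is trivial when either argument lies in $I$. For $y,y'\in J$, part (1) gives $\omega(x,yy')=\omega(y'x,y)=1$. The elements $1+yy'$ generate $1+J^2$, because such products span each $J^m/J^{m+1}$ with $m\geq2$. Since $C^2\subseteq I$, the groups $(1+C)/(1+I)$ and $(1+J)/(1+I+J^2)$ are the additive groups in (3).
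\end{proof}

\subsection{The descent}
By Lemma \ref{lem:omega}, the set
\[
I^+=\{x\in C\mid\omega(x,C)=1\}
\]
is an ideal that contains $I$, and $(1+I^+)/\Ker\zeta$ is abelian. We call the datum \emph{terminal} if $I^+=I$. If it is not terminal, its \emph{successors} are the data $(B_{\zeta^+},I^+,\zeta^+)$, where $\zeta^+$ runs over the linear characters of $1+I^+$ that extend $\zeta$.

\begin{definition}
A \emph{type} of $A$ is a terminal datum that is reached from $(A,0,1)$ by repeatedly passing to a successor. We write $\mathcal T(A)$ for the set of types.
\end{definition}

\begin{lemma}\label{lem:terminal}
For a terminal datum we have $J^2+\pi B\subseteq I$. Moreover, $X=J/I$ has even dimension over $\F_q$, and $\omega$ is non-degenerate on $X$.
\end{lemma}
\begin{proof}
Suppose that $J^2\not\subseteq I$, and let $m\geq2$ be maximal with $J^m\not\subseteq I$. Then $J^m\subseteq C$, and $\omega(C,J^m)=1$ by Lemma \ref{lem:omega}(3). As $\omega$ is skew-symmetric on $C$, we get $J^m\subseteq I^+=I$, a contradiction. So $C=J$, and $\omega$ is non-degenerate on $X$.

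Since $\pi$ is central, $\omega(\pi b,y)=\omega(\pi,by)=1$ for $b\in B$ and $y\in J$. Hence $\pi B\subseteq I$. For $c\in\Ow$ we have $\omega(cx,y)=\omega(x,cy)$ and $\omega(cx,x)=1$. So $\omega$ is the composite of an alternating $\F_q$-bilinear form with a character of $\F_q$, and $\dim X$ is even.
\end{proof}

\subsection{Extension of the Heisenberg representation}
Let $(B,I,\zeta)$ be terminal. By Lemmas \ref{lem:omega} and \ref{lem:terminal} and the Stone--von Neumann theorem, $1+J$ has a unique irreducible representation $\eta$ above $\zeta$, of dimension $|X|^{1/2}$. By uniqueness, $\eta$ is $B^\times$-invariant.

\begin{proposition}\label{prop:extension}
The representation $\eta$ extends to $B^\times$.
\end{proposition}
\begin{proof}
By \cite[Corollary 11.31]{Isaacs} it suffices to extend $\eta$ to the preimage of a Sylow subgroup of $\ol B^\times$, for each prime. For primes other than $p$ this is \cite[Corollary 8.16]{Isaacs}, since $1+J$ is a $p$-group.

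For the prime $p$, lift the diagonal matrix units of the simple factors of $\ol B$ to orthogonal idempotents $e_1,\ldots,e_m\in B$ with sum $1$. Put
\[
\mathfrak l=\bigoplus_ie_iJe_i,\qquad\mathfrak u=\bigoplus_{i<j}e_iBe_j.
\]
Then $P=1+\mathfrak u+J$ is the preimage of the Sylow $p$-subgroup of unitriangular matrices.

By Lemma \ref{lem:omega}(1), $\omega$ pairs $e_iXe_j$ perfectly with $e_jXe_i$ and trivially with the other Peirce components. So $X_0=\bigoplus_ie_iXe_i$ is non-degenerate, and $|X|=|X_0||X_-|^2$ for $X_-=\bigoplus_{i>j}e_iXe_j$. Let $\eta_0$ be the representation of $1+\mathfrak l$ of dimension $|X_0|^{1/2}$ on which $1+(\mathfrak l\cap I)$ acts by $\zeta$. Inflate it to $1+\mathfrak l+\mathfrak u$ through the projection onto the diagonal.

The intersection of $1+\mathfrak l+\mathfrak u$ with $1+I$ is generated by $1+(\mathfrak l\cap I)$ and the elements $1+e_ize_j$ with $z\in I$ and $i<j$. On the latter we have $\zeta(1+e_ize_j)=\zeta(1+ze_je_i)=1$. So $\eta_0$ agrees with $\zeta$ on the intersection. It therefore extends to the group $H=1+\mathfrak l+\mathfrak u+I$, with $1+I$ acting by $\zeta$.

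Now $[P:H]=|X_-|$. Hence $\Ind_H^P\eta_0$ has dimension $|X|^{1/2}$, and $1+I$ acts on it by $\zeta$. Its restriction to $1+J$ must be $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Part (1) has just been proved. For a non-terminal datum, $1+I^+$ is normal in $B^\times$ and acts on each object of $\Rep(B^\times\mid\zeta)$ through linear characters. By Lemma \ref{lem:stab} and the Clifford correspondence, induction is an equivalence
\[
\bigoplus_{\zeta^+}\Rep(B_{\zeta^+}^\times\mid\zeta^+)\xrightarrow{\ \sim\ }\Rep(B^\times\mid\zeta),
\]
where $\zeta^+$ runs over representatives of the $B^\times$-orbits of extensions of $\zeta$. The ideals grow strictly, so every chain of successors ends in a type. A chain is determined by its last term, because each ideal is determined by the preceding datum and each character is a restriction of the last one. The construction commutes with conjugation. Iterating, we find that induction is an equivalence
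\[
\bigoplus_{\mathcal T(A)/A^\times}\Rep(B^\times\mid\zeta)\xrightarrow{\ \sim\ }\Rep(A^\times).
\]
For a type, $\sigma\mapsto\kappa\otimes\sigma$ is an equivalence $\Rep(\ol B^\times)\to\Rep(B^\times\mid\zeta)$ by Gallagher's theorem \cite[Corollary 6.17]{Isaacs}.
\end{proof}

\section{Dimension polynomials and a proof of Theorem \ref{thm:C}}

Write $V\in\Irr(A^\times)$ as $\Ind_{B^\times}^{A^\times}(\kappa\otimes\sigma)$. Each simple factor $\M_m(\F_{q^d})$ of $\ol B$ contributes to $\dim\sigma$ an expression \eqref{eq:green} with $Q=q^d$. Let $H(V)$ be the multiset of all the exponents $d\cdot d(\rho)\cdot h$ in the denominators. We call these the \emph{hooks} of $V$. Since $\len X$ is even,
\begin{equation}\label{eq:dim}
\dim V=[A^\times:B^\times]\,|X|^{1/2}\dim\sigma=q^e\,\frac{\Pi_A(q)}{\prod_{h\in H(V)}(q^h-1)}
\end{equation}
for an integer $e$. Let $\deg V$ be the degree of the right-hand side as a rational function of $q$, and define $\deg\sigma$ in the same way. Since $q^u\Pi_A(q)$ has degree $\len A$, we have
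\begin{equation}\label{eq:deg}
2\deg V=2\len(A/B)+\len X+2\deg\sigma.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We have $0\leq e\leq u$, because $\dim V$ is an integer that divides $|A^\times|$. The product $\prod_{h\in H(V)}(x^h-1)$ divides $\Pi_B(x)$, because \eqref{eq:green} is a polynomial. It remains to show that $\Pi_B$ divides $\Pi_A$.

The $m$-th cyclotomic polynomial occurs in $\Pi_A$ with multiplicity $\sum_i\lfloor n_i\gcd(m,d_i)/m\rfloor$. A vector space over $\F_{q^{d_i}}$ admits a commuting action of $\F_{q^m}$ exactly when its dimension is divisible by $m/\gcd(m,d_i)$. So this multiplicity is the largest $k$ for which the product of $k$ copies of $\F_{q^m}$ embeds, not necessarily unitally, in the $\F_q$-algebra $\ol A$. The same holds for $B$. Finally, $\ol B$ is the semisimple quotient of the image of $B$ in $\ol A$, so it embeds in $\ol A$ by Wedderburn's principal theorem.

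For $G_\lambda(\Ow)$, the polynomial $x^u\Pi_A(x)$ depends only on $\lambda$.
\end{proof}

\section{Configurations of matrices and a proof of Theorem \ref{thm:D}}

We show that a suitably chosen dimension records the lengths of the hom-spaces within a finite family of small matrices. We choose the family so that it exists over $\F_p[t]/t^{10}$ but not over an unramified ring of characteristic $p^{10}$.

Throughout this section $\ell=10$ and $A=\M_n(\Ow_\ell)$. Fix a character $\psi$ of $\Ow_\ell$ that is non-trivial on $\pi^{\ell-1}\Ow_\ell$. Every additive character of $A$ has the form $\xi(a)=\psi(\tr\beta a)$ for a matrix $\beta$. We write $[a,b]=ab-ba$, and $\perp$ denotes orthogonality in $A$ for the bicharacter $\xi([a,b])$. Its radical $A^\xi$ is the centraliser of $\beta$.

\subsection{Types and matrices}
Let $I$ be an ideal of an algebra $B$ with $I^p=0$. The truncated exponential and logarithm are inverse bijections between $I$ and $1+I$. By the Lazard correspondence \cite{Lazard}, the linear characters of $1+I$ are the maps $\zeta=\xi\circ\log$, where $\xi$ is an additive character of $I$ that is trivial on $[I,I]$.

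\begin{lemma}\label{lem:log}
In this situation $B_\zeta=\{b\in B\mid\xi([b,I])=1\}$. If $B_\zeta=B$, then $\omega(x,y)=\xi([x,y])$.
\end{lemma}
\begin{proof}
Suppose that $xy,yx\in I$, and put $y'=y\sum_{i=0}^{p-2}(-xy)^i/(i+1)$. Then $\log(1+xy)=xy'$ and $\log(1+yx)=y'x$, so
\[
\zeta(1+xy)\,\zeta(1+yx)^{-1}=\xi([x,y']).
\]
For fixed $x\in B$, the map $y\mapsto y'$ is a bijection of $I$. Indeed, if $y_1-y_2\in I^m$, then $y_1'-y_2'\equiv y_1-y_2$ modulo $I^{m+1}$. This gives the first assertion. The second holds because $y'-y\in I$.
\end{proof}

We say that a type $(B,I,\zeta)$ \emph{matches} a character $\xi$ of $A$ if $I^p=0$ and $\zeta=\xi\circ\log$ on $1+I$.

\begin{lemma}\label{lem:match}
If $(B,I,\zeta)$ matches $\xi$, then $B=I^\perp$ and $B^\perp=I+A^\xi\subseteq B$, and
\begin{equation}\label{eq:rank}
\len(A/A^\xi)=2\len(A/B)+\len(B/B^\perp).
\end{equation}
If $\Ow_\ell^n$ has length at most $p$ as an $A^\xi$-module, then some type matches $\xi$.
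\end{lemma}
\begin{proof}
Let $(B_i,I_i,\zeta_i)$ be the chain that leads to the type. We have $B_0=A=I_0^\perp$. If $B_i=I_i^\perp$, then $I_{i+1}^\perp\subseteq B_i$, and Lemma \ref{lem:log} gives $B_{i+1}=I_{i+1}^\perp$. Thus $B=I^\perp$ and $B^\perp=I+A^\xi$. Equation \eqref{eq:rank} follows from $\len(B^\perp/A^\xi)=\len(A/B)$.

For the last assertion we build the chain inductively, with $\zeta_i=\xi\circ\log$. The algebra $B_i=I_i^\perp$ contains $A^\xi$. It therefore has a faithful module of length at most $p$, and $J(B_i)^p=0$. By Lemma \ref{lem:log}, $\xi$ is trivial on $[I_i^+,I_i^+]$. So $\xi\circ\log$ defines a successor, unless the datum is terminal.
\end{proof}

\subsection{The configuration}
For square matrices $Y,Y'$ over $\Ow_\ell$, let $\hom(Y,Y')$ be the length of $\{Z\mid ZY=Y'Z\}$. By trace duality it is symmetric in $Y$ and $Y'$. It is unchanged by unramified base change. For the companion matrices of monic polynomials $f$ and $g$, it is the length of $\Ow_\ell[x]/(f,g)$.

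If $Y$ has size $w\leq2$, then $\hom(Y,Y)\geq w\ell$, with equality only if $Y$ is conjugate to a companion matrix. Indeed, if $w=2$ and $i\leq\ell$ is maximal such that $Y$ is scalar modulo $\pi^i$, then $\hom(Y,Y)=2\ell+2i$.

Fix a prime $p>10^5$. Its binary expansion gives a sequence $1=m_0<m_1<\cdots<m_s=p$ with $s\leq2\log_2p$, in which every term after the first is a sum of two earlier terms, possibly equal. Let $\cA\subset\F_p$ be the set of the residues of the $m_i$. Then $0,1\in\cA$, and $|\cA|=s+1$ satisfies
\begin{equation}\label{eq:small}
20\,|\cA|\,(|\cA|+1)<p.
\end{equation}
So we can choose $\theta\in\F_p\smallsetminus(\cA-\cA)$, and distinct elements $\epsilon_{u,u'}\in\F_p$ for $(u,u')\in\cA^2$. Define polynomials over $\F_p[t]/t^{10}$ by
\begin{align*}
f_u&=x-t^4u &&(u\in\cA\sqcup(\cA+\theta)),\\
f_{u,u'}&=(x-t^4u)\bigl(x-t^4(u'+\theta)-t^8\epsilon_{u,u'}\bigr) &&(u,u'\in\cA).
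\end{align*}
List their companion matrices as $X_1,\ldots,X_k$. Let $w_j\in\{1,2\}$ be the size of $X_j$, and put $h_{ij}=\hom(X_i,X_j)$. Distinct $X_j$ of the same size have distinct traces modulo $t^9$. By \eqref{eq:small} we have $\ell\sum_jw_j<p$.

\begin{lemma}\label{lem:noconfig}
If $p$ is a uniformiser of $\Ow$, then there are no matrices $Y_j\in\M_{w_j}(\Ow_\ell)$ with $\hom(Y_i,Y_j)=h_{ij}$ for all $i,j$.
\end{lemma}
\begin{proof}
Suppose that there are. Since $h_{jj}=w_j\ell$, we may take them to be the companion matrices of polynomials $g_u=x-y_u$ and $g_{u,u'}=x^2-c_{u,u'}x+d_{u,u'}$.

Comparing with the $f$'s, we see that $y_u-y_v$ has valuation $4$ for $u\neq v$, and that $g_{u,u'}$ vanishes at $y_u$ and at $y_{u'+\theta}$. Subtracting these two values gives
\[
c_{u,u'}\equiv y_u+y_{u'+\theta}\pmod{p^6}.
\]
Now let $u,u',v,v'\in\cA$ satisfy $u+u'=v+v'$. Then $f_{u,u'}\equiv f_{v,v'}$ modulo $t^8$, so $\Ow_\ell[x]/(g_{u,u'},g_{v,v'})$ has length at least $16$. Thus $g_{u,u'}-g_{v,v'}$ generates a submodule of length at most $4$ in the free module $\Ow_\ell[x]/(g_{v,v'})$. This forces $c_{u,u'}\equiv c_{v,v'}$ modulo $p^6$. Hence
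\[
y_u+y_{u'+\theta}\equiv y_v+y_{v'+\theta}\pmod{p^6}.
\]
The case $(v,v')=(u',u)$ shows that $y_{u+\theta}-y_u$ is independent of $u$ modulo $p^6$. So $y_u+y_{u'}\equiv y_v+y_{v'}$ whenever $u+u'=v+v'$.

Taking $v'=0$, we get $y_{m_i}-y_0\equiv m_i(y_1-y_0)$ by induction on $i$. For $m_s=p$ this says that $p(y_1-y_0)\equiv0$ modulo $p^6$. But $p(y_1-y_0)$ has valuation $5$.
\end{proof}

\subsection{The representation in equal characteristic}
Fix algebraically independent real numbers $\gamma_1,\ldots,\gamma_k\in(1,2)$. For each large $N$, use the prime number theorem to choose distinct odd primes $b_j$ with $b_j/N\to\gamma_j$. Put $n=\sum_jw_jb_j$. We are interested in the representations $V\in\Irr(A^\times)$ that satisfy
\begin{equation}\label{eq:target}
H(V)=\{b_1,\ldots,b_k\},\qquad\len A-2\deg V=\sum_{i,j}h_{ij}b_ib_j-\sum_jb_j(b_j-1).
\end{equation}

\begin{proposition}\label{prop:exists}
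If $\Ow=\F_q[[t]]$ with $q$ a power of $p$, then some $V$ satisfies \eqref{eq:target}.
\end{proposition}
\begin{proof}
Let $\xi$ correspond to $\beta=\bigoplus_jX_j^{\oplus b_j}$. Then $\len A^\xi=\sum_{i,j}h_{ij}b_ib_j$, and $A^\xi$ contains $S=\prod_j\M_{b_j}(\Ow_\ell)$. The $S$-module $\Ow_\ell^n$ has length $\ell\sum_jw_j<p$. By Lemma \ref{lem:match}, some type $(B,I,\zeta)$ matches $\xi$, and $S\subseteq B$. We claim that $\ol B=\ol S$.

Let $e\in S$ be the projection onto one copy of $X_j$. We first show that $e\ol Be=\F_q$. This is clear if $w_j=1$. If $w_j=2$, then $e\ol Be$ is a semisimple quotient of a subalgebra of $\M_2(\F_q)$. So it is either $\M_2(\F_q)$ or has dimension at most two.

Suppose that $e\ol Be=\M_2(\F_q)$. Then $eBe=eAe$ by Nakayama's Lemma. Since $\pi B\subseteq I$, the character $\xi$ is trivial on $[eAe,\pi eAe]$. Hence $\pi X_j$ is scalar, which is false.

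Suppose that $e\ol Be$ has dimension two. The $\F_q$-space $B/I$ carries the alternating form $\tr\beta[a,b]$, with values in $\pi^{\ell-1}\Ow_\ell\cong\F_q$. Since $e\in A^\xi$, the component $eBe/eIe$ is orthogonal to the other Peirce components. In it, $eXe$ is a non-degenerate subspace of codimension two. The orthogonal complement of $eXe$ is a plane that contains the non-zero radical vector $e$, so the whole plane lies in the radical. As $B^\perp=I+A^\xi$, the algebra $eA^\xi e$ maps onto $e\ol Be$. This is impossible, because $eA^\xi e=\Ow_\ell[X_j]$ is local with residue field $\F_q$.

Next, let $e$ and $e'$ belong to $X_i$ and $X_j$, and suppose that their images lie in the same simple factor of $\ol B$. Then $e=yy'$ and $e'=y'y$ for some $y,y'\in B$, so $w_i=w_j$. For $z\in\pi\Ow$ we have $zy\in I$, and hence $\xi(ze)=\xi(ze')$. So $X_i$ and $X_j$ have the same trace modulo $t^9$, and $i=j$. This proves the claim.

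We now have $B=S+J(B)$ and $S\subseteq B^\perp$. Also $B^\perp\cap J(B)=I$ by Lemma \ref{lem:terminal}. Therefore $B/B^\perp\cong X$. Let $\sigma$ be an outer product of cuspidal representations of the groups $\GL_{b_j}(\F_q)$. Its hooks are the $b_j$, and $2\deg\sigma=\sum_jb_j(b_j-1)$. By \eqref{eq:deg} and \eqref{eq:rank}, the corresponding $V$ satisfies \eqref{eq:target}.
\end{proof}

\subsection{Recovering the configuration from a dimension}
Write $\Ow^{(b)}$ for the unramified extension of $\Ow$ of degree $b$, and $\Gamma_b$ for its Galois group.

\begin{lemma}\label{lem:density}
Fix $w$, let $b$ be prime, and let $Y\in\M_w(\Ow^{(b)}_\ell)$. The function $\tau\mapsto\hom(Y,\tau Y)$ on $\Gamma_b$ takes its minimum value at all but $o(b)$ elements as $b\to\infty$, uniformly in $\Ow$ and $Y$.
\end{lemma}
\begin{proof}
Let $m\leq w^2\ell$ be the minimum. Lift $Y$ to $\Ow^{(b)}$, and let $v_i$ be the least valuation of an $i\times i$ minor of the operator $Z\mapsto ZY-(\tau Y)Z$. The Smith normal form gives
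\[
\hom(Y,\tau Y)=\min_{0\leq i\leq w^2}\bigl(v_i+(w^2-i)\ell\bigr).
\]
Let $y$ be the vector of all monomials of degree at most $w^2$ in the entries of $Y$. Each minor is an $\Ow^{(b)}$-linear form in $\tau y$, with coefficients independent of $\tau$. So the set of $\tau$ with $\hom(Y,\tau Y)>m$ has the form
\[
Z_L=\{\tau\in\Gamma_b\mid\tau y\in L\},
\]
where $L$ is a submodule of a free $\Ow^{(b)}_{m+1}$-module of bounded rank.

We show by induction on the length of $L$ that $Z_L\neq\Gamma_b$ implies $|Z_L|=o(b)$. If $L$ is $\Gamma_b$-stable, for instance if $L=0$, then $Z_L$ is empty. Otherwise, as $b$ is prime, $L\cap\rho L$ is shorter than $L$ for every $\rho\neq1$. Then
\[
|Z_L|(|Z_L|-1)=\sum_{\rho\neq1}|Z_L\cap\rho Z_L|=\sum_{\rho\neq1}|Z_{L\cap\rho L}|=o(b^2).\qedhere
\]
\end{proof}

We need two standard facts about separable $\Ow$-algebras. First, every algebra $B$ has a separable subalgebra $S$ with $S+J(B)=B$ and $S\cap J(B)=\pi S$ \cite{Azumaya}. Second, let $Y'\subseteq Y$ be bimodules over a separable algebra $S$. Then a character of $Y'$ that is trivial on $[S,Y']$ extends to a character of $Y$ that is trivial on $[S,Y]$. To see this, take any extension and precompose it with $y\mapsto\sum_iv_iyu_i$, where $\sum_iu_i\otimes v_i$ is a separability idempotent.

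\begin{proposition}\label{prop:recover}
The following holds for all sufficiently large $N$ and every $\Ow$ of residue characteristic $p$. If some $V$ satisfies \eqref{eq:target}, then there are matrices $Y_j$ of size $w_j$ over $\Ow^{(b_1\cdots b_k)}_\ell$ with $\hom(Y_i,Y_j)=h_{ij}$ for all $i,j$.
\end{proposition}
\begin{proof}
Write $V=\Ind_{B^\times}^{A^\times}(\kappa\otimes\sigma)$, and put $J=J(B)$.

\smallskip
\emph{Step 1: a torus.} A partition with at least two boxes would contribute hooks $d'$ and $d'h$ with $h>1$, and these cannot both be prime. So every non-empty partition attached to $\sigma$ is a single box. Thus each simple factor $\M_m(\F_{q^d})$ of $\ol B$ accounts for a set of the $b_j$ that are divisible by $d$ and have sum $md$. Hence $\ol B$ has a subalgebra $T\cong\prod_j\F_{q^{b_j}}$ that is its own centraliser, and \eqref{eq:green} gives
\[
2\deg\sigma=\len\ol B-\len T.
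\]
Choose a separable $S\subseteq B$ as above. Applying the same fact to the preimage of $T$ in $S$, lift $T$ to a separable subalgebra $\wt T\subseteq S$. It is a quotient of $\prod_j\Ow^{(b_j)}$.

As a $\wt T$-module, $\Ow_\ell^n$ is $\bigoplus_j(\Ow_\ell^{(b_j)})^{w_j'}$, where $\sum_jw_j'b_j=\sum_jw_jb_j$. The $w_j'$ are bounded independently of $N$, and the $\gamma_j$ are linearly independent over $\mathbb Q$. So $w'_j=w_j$ for large $N$. In particular $\Ow_\ell^n$ has length less than $p$ over $B$, and $J^p=0$.

\smallskip
\emph{Step 2: a matrix.} By Lemma \ref{lem:log}, $\zeta\circ\exp$ is trivial on $[B,I]$. Extend it to a character $\xi_0$ of $B$ that is trivial on $[S,B]$. The $b_j$ are distinct, so $T=\F_q[c]$ for some $c$. Let $\xi_1$ be the character of $\ol B$ that corresponds to $c$ under the reduced trace pairing, inflated to $B$. Then $\xi_0\xi_1$ is trivial on $[\wt T,B]$. Extend it to a character $\xi$ of $A$ that is trivial on $[\wt T,A]$.

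The type of $V$ matches $\xi$, and $\wt T\subseteq A^\xi$. The subspaces $S$ and $J$ of $B=S+J$ are orthogonal. The radical of the form on $J$ is $I$, and its radical on $S$ is the preimage of $T$. Hence
\[
\len(B/B^\perp)=\len X+\len\ol B-\len T.
\]
By \eqref{eq:deg} and \eqref{eq:rank}, we get $\len A^\xi=\len A-2\deg V$.

\smallskip
\emph{Step 3: comparing coefficients.} The matrix $\beta$ of $\xi$ commutes with $\wt T$, so it is a direct sum of matrices $Y_j\in\M_{w_j}(\Ow_\ell^{(b_j)})$. Over $\Ow_\ell^{(b_1\cdots b_k)}$ it is conjugate to $\bigoplus_j\bigoplus_{\tau\in\Gamma_{b_j}}\tau Y_j$. For $i\neq j$, the Galois group of this ring acts transitively on $\Gamma_{b_i}\times\Gamma_{b_j}$. Therefore \eqref{eq:target} becomes
\begin{equation}\label{eq:compare}
\sum_{i\neq j}b_ib_j\hom(Y_i,Y_j)+\sum_jb_j\sum_{\tau}\hom(Y_j,\tau Y_j)=\sum_{i\neq j}h_{ij}b_ib_j+\sum_j(h_{jj}-1)b_j^2+\sum_jb_j.
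\end{equation}
Put $\nu_j=\min_\tau\hom(Y_j,\tau Y_j)$. Dividing by $N^2$ and using Lemma \ref{lem:density}, we obtain
\[
2\sum_{i<j}\gamma_i\gamma_j\bigl(\hom(Y_i,Y_j)-h_{ij}\bigr)+\sum_j\gamma_j^2(\nu_j-h_{jj}+1)=o(1).
\]
The coefficients are bounded integers and the $\gamma_j$ are algebraically independent. So for large $N$ all the coefficients vanish. This proves the assertion for $i\neq j$, and it reduces \eqref{eq:compare} to
\[
\sum_jb_j\sum_\tau\bigl(\hom(Y_j,\tau Y_j)-\nu_j\bigr)=\sum_jb_j.
\]
All the summands on the left are non-negative. The summand for $\tau=1$ is at least $1$, since $\hom(Y_j,Y_j)\geq w_j\ell=h_{jj}=\nu_j+1$. It must therefore equal $1$, so $\hom(Y_j,Y_j)=h_{jj}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Take $N$ as in Proposition \ref{prop:recover}. It depends only on $p$, and it determines $n$. Let $V$ be the representation of $\GL_n(\F_q[t]/t^{10})$ given by Proposition \ref{prop:exists}. Suppose that an irreducible representation $V'$ of $\GL_n(W(\F_q)/p^{10})$ has the same dimension. By \eqref{eq:dim}, the two exponents $e$ agree, and
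\[
\prod_{h\in H(V')}(q^h-1)=\prod_j(q^{b_j}-1).
\]
By Zsigmondy's theorem \cite{Zsig}, for $q\geq3$ and $h\geq3$ some prime divides $q^h-1$ and divides no $q^{h'}-1$ with $0<h'<h$. Cancel the common factors on the two sides. The largest remaining exponent, if there is one, is then at most $2$. As every $b_j$ is at least $3$, nothing remains on the right, and hence nothing remains on the left.

So $H(V')=H(V)$ and $\deg V'=\deg V$, and $V'$ satisfies \eqref{eq:target}. Proposition \ref{prop:recover} now contradicts Lemma \ref{lem:noconfig}, because $p$ is a uniformiser of every unramified extension of $W(\F_q)$.
\end{proof}

\section{Examples}

\subsection{The groups $\GL_a(\Ow_2)$}
Let $\C$ consist of the free $\Ow_2$-modules, and let $F=\Hom(\Ow_2,-)$. Then $\Aut(F)=\Ow_2^\times$, and the group of the frame $(F,\rad F,\soc F)$ is $1+\pi\Ow_2$. If a character $U$ is non-trivial on this subgroup, the recursion gives $\Lambda=\{0\}$. Otherwise it passes through Case 2 and gives $\Lambda=\{0,1\}$. The corresponding representations of $\GL_a(\Ow_2)$ exist for $a\geq1$ and $a\geq2$ respectively, and have dimensions
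\[
\frac{q^{a-1}(q^a-1)}{q-1}\qquad\text{and}\qquad\frac{(q^a-1)(q^{a-1}-1)}{q-1}.
\]
For $a=2$ these are the familiar dimensions $q^2+q$ and $q^2-1$.

\subsection{The Heisenberg factor}\label{ex:heis}
Let $E=\F_{q^2}$ and $A=E\oplus E\varpi\oplus E\varpi^2$, where $\varpi^3=0$ and $\varpi c=c^q\varpi$ for $c\in E$. Let $\chi$ be an additive character of $E$ that is non-trivial on $\{c-c^q\mid c\in E\}$, and put $\zeta(1+c\varpi^2)=\chi(c)$. Then $(A,E\varpi^2,\zeta)$ is a type, with $\omega(x\varpi,y\varpi)=\chi(xy^q-x^qy)$, and $\kappa$ has dimension $q$.

If $\kappa$ is induced from $B^\times$ for a subalgebra $B$, then $[A^\times:B^\times]$ divides $q$, so $B$ maps onto $E$. Then $B$ contains a field of order $q^2$, and the index is a power of $q^2$. Hence $B=A$. So the conclusion of Gutkin's conjecture fails for general algebras, even when $\ol A$ is a field, and the factor $\kappa$ in Theorem \ref{thm:B} cannot be replaced by a linear character.

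\end{document}
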